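# The surface tension of hives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knutson–Tao hives play the role for sums of Hermitian matrices that Gelfand–Tsetlin patterns play for minors. Their surface tension σ governs the large deviations of the spectrum of a sum of random matrices, but it has been known only up to bounds and degenerate limits. We compute σ exactly for every Hessian and express it through a Painlevé VI transcendent. At the symmetric point, $e^{-\sigma(1,1,1)}=6e^{-3/2}$. We also prove that σ is strictly convex, and that its Euler–Lagrange equation is a pair of coupled complex Burgers equations.

## 1. Introduction

### 1.1 The problem and previous results

Johnston and Prochno [JP] computed the surface tension of Gelfand–Tsetlin patterns and used it to explain free compression as an entropy maximiser. They describe the analogous programme for hives and free convolution as an outstanding open problem. Its first missing ingredient is the surface tension of hives.

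On $\mathbb Z^2$ put $e_3=e_1+e_2$ and $\nabla_jh(v)=h(v+e_j)-h(v)$. The three rhombus operators are
$$\Delta_0=\nabla_1\nabla_3,\qquad \Delta_1=-\nabla_1\nabla_2,\qquad \Delta_2=\nabla_2\nabla_3 .$$
A *hive* [KT] is a function with all $\Delta_ih\le0$. For $s=(s_0,s_1,s_2)\in(0,\infty)^3$, let $P_N(s)$ be the polytope of mean-zero functions on $(\mathbb Z/N)^2$ with $\Delta_ih\le s_i$ for $i=0,1,2$. The *surface tension* is
$$\sigma(s)=-\lim_{N\to\infty}N^{-2}\log\operatorname{vol}P_N(s).$$
The limit exists and is convex and symmetric in $s_0,s_1,s_2$. It satisfies [N1, NS]
$$\sigma(cs)=\sigma(s)-\log c,\qquad \tfrac12\min_i s_i\le e^{-\sigma(s)}\le e\min_i s_i. \tag{1.1}$$
A function $h(x,y)$ has local parameters $s$ when $-\operatorname{Hess}h=H(s)$, where
$$H(s)=\begin{pmatrix}s_0+s_1&-s_1\\-s_1&s_1+s_2\end{pmatrix}.$$

Narayanan and Sheffield [NS] proved a large deviation principle for the spectrum of a sum of two independent unitarily invariant matrices. Apart from explicit Vandermonde terms, its rate function is the minimum of $\int\sigma$ over continuum hives on a triangle with given boundary values.

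The following was known about σ itself.

* The limit $s_2\to\infty$ is the Gelfand–Tsetlin formula of [JP].
* Gangopadhyay and Narayanan [GN] bounded $e^{-\sigma}$ between constant multiples of $s_0s_1s_2(s_0+s_1+s_2)/\prod_{i<j}(s_i+s_j)$. They also computed the minimum of $\int\sigma$ for semicircular boundary data.
* Narayanan [N2] calls the lack of a formula one of the main obstacles in the subject and proposes two approximations. The better one gives $e^{-\sigma(1,1,1)}\approx1.298$.
* Strict convexity appears as a hypothesis in the concentration results of [N1].

### 1.2 Results

Let $\Theta=(0,\infty)^2\times[0,\infty)$. For $\theta=(\alpha_1,\alpha_2,\delta)\in\Theta$ define
$$k_j(t)=e^{-\delta t}\,\frac{\sin\alpha_jt}{\pi t},\qquad (A_jg)(t)=\int_0^\infty k_j(t+r)g(r)\,dr .$$
We show that $\|A_j\|\le\frac12$ on $L^2(0,\infty)$. So for each $L\in\mathbb R^2$ the system
$$g_1=L_1k_1+A_1g_2,\qquad g_2=L_2k_2+A_2g_1 \tag{1.2}$$
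is solved by a geometrically convergent Neumann series. Define a $2\times2$ matrix $K$ and a vector $s(\theta)$ by
$$(g_1(0),g_2(0))^T=KL,\qquad H(s(\theta))=K^{-1}.$$

**Theorem 1 (exact formula).** The map $\theta\mapsto s(\theta)$ is continuous and sends Θ onto $\{0<s_1\le\min(s_0,s_2)\}$. Let $s=s(\theta)$, solve (1.2) with $L=(s_0,s_2)$, and put $g=g_1g_2$. Then
$$\boxed{\ \sigma(s)=s_1\,g'(0)+\int_0^\infty\frac{e^{-t}-g(t)}{t}\,dt.\ }$$
By symmetry this determines σ everywhere. In particular, $e^{-\sigma(1,1,1)}=6e^{-3/2}=1.3387\ldots$

Put
$$X=\frac{4\delta^2+(\alpha_1-\alpha_2)^2}{4\alpha_1\alpha_2}.$$

**Theorem 2 (Painlevé VI).** The quantity $\zeta=\det K/(4\alpha_1\alpha_2)$ depends only on $X$. It satisfies $\zeta(0)=1/36$ and, for $X>0$,
$$\big(X(1+X)\zeta''\big)^2=4\zeta'\,(\zeta-X\zeta')\,\big((1+X)\zeta'-\zeta\big).$$
For $s=s(\theta)$,
$$e^{-\sigma(s)}=2\sqrt3\,e^{-3/2}\sqrt{s_0s_1+s_1s_2+s_2s_0}\ \exp\Big(-\int_0^X\frac{x(1+x)\zeta''(x)}{4\zeta(x)^2}\,dx\Big).$$

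The differential equation says that $-\zeta(-t)$ solves the sigma form of Painlevé VI [JM] with all four parameters zero.

**Theorem 3.** σ is strictly convex on $(0,\infty)^3$.

For the last theorem set $p_j=\delta+i\alpha_j$ and
$$f_1(z)=L_1+\int_0^\infty e^{-tz}g_2(t)\,dt,\qquad f_2(z)=L_2+\int_0^\infty e^{-tz}g_1(t)\,dt .$$
A superscript $(k)$ denotes the solution with $(g_1(0),g_2(0))=e_k$.

**Theorem 4 (Burgers equations).** Let θ be a smooth map from a simply connected planar domain to $\Theta\cap\{\delta>0\}$. The following are equivalent.

1. $H(s(\theta))=-\operatorname{Hess}h$ for a solution $h$ of the Euler–Lagrange equation of $\int\sigma$.
2. For some smooth real function $c$, the functions $w_1=p_1+c$ and $w_2=p_2-c$ satisfy
$$f_j^{(2)}(p_j)\,\partial_xw_j=f_j^{(1)}(p_j)\,\partial_yw_j,\qquad j=1,2 .$$

Theorem 1 makes the integrand in the rate function of [NS] explicit. Theorem 3 verifies the hypothesis of [N1] at every $s$. Averaging two minimisers, it also shows that all finite-energy minimisers of $\int\sigma$ with given boundary values have the same absolutely continuous Hessian. We do not prove that the singular part of the Hessian is unique. Theorem 4 is the hive counterpart of the Burgers equation for free compression in [JP].

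As a check, let $\alpha_2\to0$. Then $s_2\to\infty$, $s_0+s_1\to\pi/\alpha_1$ and $s_1\to\arg(2\delta+i\alpha_1)/\alpha_1$. Theorem 1 becomes
$$e^{-\sigma}=\frac{e}{|2\delta+i\alpha_1|}=\frac e\pi(s_0+s_1)\sin\frac{\pi s_1}{s_0+s_1},$$
which is the formula of [JP].

### 1.3 Method and credit

Integer hives correspond to square–triangle tilings (see [ZJ]). Widom [W] found a Bethe ansatz for those tilings. Kalugin [Ka] solved it, non-rigorously, on a special locus where two curves of Bethe roots share their endpoints. Our Bethe equations are a continuum version of Widom's, and our use of monodromy is inspired by Kalugin.

Rigorous Bethe ansatz for the six-vertex model is developed in [DKKMT]. Bufetov and Obukhov [BO] treat complex roots for square ice by a scheme parallel to ours: solve a linear equation on a segment, recover the root contour, and identify the Perron eigenvalue by coercivity and continuation. Painlevé VI appears there too. The pinning argument in Section 3 is in the spirit of [N1].

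The key estimate here is Lemma 2.1. It shows that the region where the Bethe equations are monotone is a whole fundamental domain for the symmetries of σ.

## 2. The linear system

Write $j'=3-j$ and
$$\oint_j\phi=\frac1{2\pi i}\int_{\bar p_j}^{p_j}\phi(w)\,dw,\qquad (\mathsf C_jf)(z)=\oint_j\frac{f(w)}{z+w}.$$
When $\delta=0$ the integrals use boundary values from the right.

The Laplace transform identifies real $L^2(0,\infty)$ with the space $\mathcal H$ of Hardy-class $H^2$ functions on $\operatorname{Re}z>0$ that are real on the real axis. Since $k_j(t)=\oint_je^{-tw}$, it carries $A_j$ to $\mathsf C_j$. Thus (1.2) reads
$$f_j=L_j+\mathsf C_{j'}f_{j'},\qquad g_j(t)=\oint_je^{-tw}f_j(w). \tag{2.1}$$
Put $n_j=g_j(0)=\oint_jf_j$.

Let $\mathcal P$ be the closed cone of $f\in\mathbb R+\mathcal H$ such that $\operatorname{Re}f\ge0$ on the half-plane and $\operatorname{Im}f\le0$ on the first quadrant.

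**Lemma 2.1.** $\mathsf C_j$ has norm at most $\frac12$ on $\mathcal H$, and it maps $\mathcal P$ into $\mathcal P\cap\mathcal H$.

*Proof.* First let $\delta=0$. Write $\alpha=\alpha_j$ and let $f\in L+\mathcal H$. By Cauchy's theorem, the symmetric integral of $f(w)/(2\pi i(z+w))$ over the whole imaginary axis equals $L/2$. Hence
$$(\mathsf C_jf)(iv)=\begin{cases}\dfrac1{2\pi i}\displaystyle\int_{|t|<\alpha}\frac{f(it)\,dt}{v+t},&|v|>\alpha,\\[3mm]\dfrac L2-\dfrac1{2\pi i}\displaystyle\int_{|t|>\alpha}\frac{f(it)\,dt}{v+t},&|v|<\alpha.\end{cases}$$
For $L=0$ these are, up to phases and a reflection, the two off-diagonal blocks of half the Hilbert transform. This gives the norm bound.

Write $f(it)=U(t)-iV(t)$, with $U$ even and $V$ odd. For $v>0$ let $I_v$ be whichever of $(0,\alpha)$ and $(\alpha,\infty)$ does not contain $v$. The formula becomes
$$(\mathsf C_jf)(iv)=\frac L2\mathbf 1_{v<\alpha}+\frac1\pi\int_{I_v}\frac{tV(t)-ivU(t)}{|t^2-v^2|}\,dt. \tag{2.2}$$
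By the Poisson formula, $f\in\mathcal P$ exactly when $U,V\ge0$ on $(0,\infty)$, and in that case $L\ge0$. So (2.2) preserves $\mathcal P$.

For $\delta>0$, the operator $\mathsf C_j$ is the one just treated, composed on both sides with the shift $f\mapsto f(\cdot+\delta)$. The shift is a contraction and preserves $\mathcal P$. ∎

The operators are strongly continuous in θ. So the solution of (2.1) is continuous on Θ, and it is real analytic where $\delta>0$. Iterating (2.1) gives
$$L_1,L_2\ge0\ \Longrightarrow\ f_j-L_j\in\mathcal P. \tag{2.3}$$

We also need a reciprocity identity. Let $\delta>0$ and suppose $\chi_j=v_j+\mathsf C_{j'}\chi_{j'}$ with analytic source terms $v_j$. Expand $\sum_j\oint_jf_j\chi_j$ once using the equation for $f$ and once using the equation for χ. The double integrals agree, so
$$\sum_jL_j\oint_j\chi_j=\sum_j\oint_jv_jf_j. \tag{2.4}$$
Constant sources show that $K$ is symmetric. By continuity this holds on all of Θ.

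Put $\ell=(\ell_1,\ell_2)=(s_0,s_2)$ and $m_{jk}=\oint_jw\,f_j^{(k)}(w)$. Part (a) of the next lemma shows that these are well defined.

**Lemma 2.2.**

(a) $K$ is positive definite and $0<s_1\le\min(s_0,s_2)$. The last inequality is strict if $\delta>0$.

(b) $\pi/2\le\alpha_j\ell_j\le\pi$.

(c) If $\delta=0$ and $\alpha_1\ge\alpha_2$, then $s_1=s_0$ and $m_{21}+2m_{22}=0$. If $\delta=0$ and $\alpha_1\le\alpha_2$, then $s_1=s_2$ and $m_{12}+2m_{11}=0$.

(d) $s_1\to0$ as $\delta\to\infty$, locally uniformly in $\alpha_1,\alpha_2$.

*Proof.* Let $L\ge0$ and $\varrho(t)=\operatorname{Re}(f_j-L_j)(\delta+it)\ge0$. At infinity, $z(f_j-L_j)\to n_{j'}$. The definition of $n_j$ and the Poisson formula give
$$n_j=\frac{L_j\alpha_j}\pi+\frac1\pi\int_0^{\alpha_j}\varrho,\qquad \frac{n_{j'}}2=\frac1\pi\int_0^\infty\varrho. \tag{2.5}$$
In particular $K_{jj}\ge\alpha_j/\pi$.

(a) Take $L=(0,1)$ and $j=1$. Then $\varrho(t)\ge\operatorname{Re}(\mathsf C_21)(\delta+it)$. This is positive for small $t$, and for all $t$ if $\delta>0$. So (2.5) gives $0<K_{12}\le K_{22}/2$, strictly if $\delta>0$. The same holds with $K_{11}$ in place of $K_{22}$. Now use
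$$(s_0,s_1,s_2)=(K_{22}-K_{12},\,K_{12},\,K_{11}-K_{12})/\det K .$$

(b) The solution with $n=(1,1)$ has $L=H(s)(1,1)^T=\ell$. Apply (2.5).

(c) By symmetry it suffices to treat $\alpha_1\ge\alpha_2$. Take $L=(0,1)$ and write $f_j(it)=U_j-iV_j$. By (2.2), the iteration that solves (2.1) preserves the two conditions
$$U_1=0\text{ on }(\alpha_2,\infty),\qquad V_2=0\text{ on }(0,\alpha_1).$$
Then (2.5) gives $n_1=n_2/2$, which means $s_0=s_1$. This solution is therefore a multiple of $f^{(1)}+2f^{(2)}$. Moreover, $f_1(z)=n_2z^{-1}-(\oint_2wf_2)z^{-2}+\cdots$ is purely imaginary for large imaginary $z$. Hence $\oint_2wf_2=0$.

(d) As $\delta\to\infty$ we have $k_j\to0$ in $L^2$, so $K\to\operatorname{diag}(\alpha_1,\alpha_2)/\pi$. ∎

From now on, $f_j$ and $g_j$ without superscript denote the solution with $n=(1,1)$ and $L=\ell$. Define
$$\lambda=-g'(0)=\sum_{j,k}m_{jk},\qquad E=\int_0^\infty\frac{e^{-t}-g(t)}t\,dt,\qquad \gamma=(\gamma_0,\gamma_1,\gamma_2)=(m_{12},\lambda,m_{21}).$$
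These are continuous on Θ. The formula in Theorem 1 reads $\sigma=E-\lambda s_1$.

## 3. The transfer operator

In this section $\ell\in(0,\infty)^2$ and $\lambda>0$ are arbitrary, and $N\ge3$. Put
$$F(\ell,\lambda)=\max_{r>0}\{-\sigma(\ell_1,r,\ell_2)-\lambda r\}.$$
The maximum exists by (1.1). The function $F$ is convex in λ and concave in ℓ.

Let Ω be the set of $(a,b)\in[0,\infty)^{\mathbb Z/N}\times[0,\infty)^{\mathbb Z/N}$ with $\sum a_i=N\ell_1$ and $\sum b_i=N\ell_2$. Let $o$ be its centre. For $t\in[0,\infty)^N$ set
$$a_i'=a_{i+1}+t_{i+1}-t_i,\qquad b_i'=b_i-t_{i+1}+t_i, \tag{3.1}$$
and define
$$(T\varphi)(a,b)=\int e^{-\lambda\sum t_i}\,\varphi(a',b')\,\mathbf 1_\Omega(a',b')\,dt .$$
Let $\Lambda=\Lambda_N(\ell,\lambda)$ be the spectral radius of $T$ on $L^2(\Omega)$.

**Lemma 3.1.** $T^2$ is compact. After rescaling Ω to a fixed set, it is norm-continuous in $(\ell,\lambda)$. The number $\Lambda^2$ is a positive, algebraically simple eigenvalue of $T^2$, and
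$$\Lambda=\lim_m(\sup T^m1)^{1/m}=\lim_m\Big(\int T^m1\Big)^{1/m}.$$

*Proof.* After two steps, $a_i''+b_i''=a_{i+2}+b_i+t_{i+2}-2t_{i+1}+t_i$. So the initial and final states determine, linearly, the vectors $t$ of both steps up to additive constants. Integrate out these two constants. This shows that $T^2$ has a bounded kernel which, after rescaling, depends continuously on the parameters at almost every point. Compactness and norm-continuity follow. So do the two limits, because $T^2$ maps $L^1$ boundedly to $L^\infty$.

A constant vector $t$ just shifts $a$ cyclically. Hence the kernel of $T^{2N}$ is positive near every interior point of the diagonal. The interior of Ω is connected, so $T^2$ is irreducible. Jentzsch's theorem states that a compact, irreducible, nonnegative kernel operator has its spectral radius as a positive, algebraically simple eigenvalue [Sch, V.5.2 and V.6.6]. ∎

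**Proposition 3.2.** If $\lambda_N\to\lambda>0$, then $N^{-1}\log\Lambda_N(\ell,\lambda_N)\to F(\ell,\lambda)$.

*Proof.* Since $\Lambda_N$ is monotone in λ and $F$ is continuous in λ, we may take $\lambda_N=\lambda$.

Work on the cylinder $\mathbb Z^2/N\mathbb Ze_3$, and call $v_1-v_2$ the *level* of $v$. A rhombus meets at most three consecutive levels. Let $s=(\ell_1,r,\ell_2)$ with $r\ge0$. For $v=(k+i,i)$ define
$$a_i^k=\ell_1-\Delta_0h(v),\qquad t_i^k=r-\Delta_1h(v),\qquad b_i^k=\ell_2-\Delta_2h(v+e_1).$$
The identities $\nabla_2\Delta_0=-\nabla_3\Delta_1=\nabla_1\Delta_2$ say that $(a^k,b^k)$ arises from $(a^{k-1},b^{k-1})$ by (3.1) with $t=t^k$. The map from $h$ on levels $1,\dots,m$ to $(t^0,\dots,t^{m-1})$ is triangular with Jacobian $\pm1$. Therefore
$$T^m1(o)=\int e^{-\lambda\sum t}\,dh,\qquad \sum t=mNr+\Sigma_{m-1}-\Sigma_m. \tag{3.2}$$
Here $h$ ranges over functions on levels $-1,\dots,m$ that vanish on levels $-1,0$ and satisfy $\Delta_ih\le s_i$. The symbol $\Sigma_k$ denotes the sum of $h$ on level $k$.

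*Pinning.* Let $r>0$. Let $Q_N(s)$ be the set of such functions with $m=N$ that also vanish on levels $N-1$ and $N$, and let $q_N(s)$ be its volume. These are exactly the functions on $(\mathbb Z/N)^2$ with $\Delta_ih\le s_i$ that vanish on two given consecutive levels. We claim that
$$N^{-2}\log q_N(s)\to-\sigma(s). \tag{3.3}$$

The convex body $P_N(s)+[-1,1]\mathbf 1$ has barycentre $0$, by translation invariance. It lies in a cube of side $O(N^2)$, because second differences along the axes are periodic and bounded above. Its marginal on the two pinned levels is log-concave. A log-concave density on $\mathbb R^n$ takes at its barycentre at least $e^{-n}$ times its supremum [Fr]. Hence $q_N(s)\ge e^{-O(N\log N)}\operatorname{vol}P_N(s)$.

Conversely, form a set $Q'$ by multiplying $Q_N(s)$ by $1-1/N$ and then allowing arbitrary values of modulus at most $\min_is_i/(4N)$ on the two pinned levels. All constraints still hold, and $\operatorname{vol}Q'=e^{-O(N\log N)}q_N(s)$. Elements of $Q'$ have mean $O(N^2)$, so $\operatorname{vol}Q'\le O(N^3)\operatorname{vol}P_N(s)$. This proves (3.3).

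*Lower bound.* Stack independent copies of $Q'$ in (3.2). No rhombus meets the free levels of two different copies, so all constraints hold. Letting the number of copies tend to infinity gives $\Lambda^N\ge e^{-\lambda N^2r}\operatorname{vol}Q'$. Now use (3.3) and maximise over $r$.

*Upper bound.* By Prékopa's theorem, $T^N1$ is log-concave. It is also invariant under simultaneous cyclic shifts of $a$ and $b$. So it is maximal at $o$, and $\Lambda^N\le T^N1(o)$.

Use (3.2) with $m=N$ and $s=(\ell_1,0,\ell_2)$. Fix the values of $h$ on levels $N-1$ and $N$, and now define $r$ by $\sum t=N^2r$. The volume of the remaining variables is a log-concave, cyclically invariant function of the fixed values. So it does not decrease if we replace the values on each of these two levels by their mean.

Next add $rk(k+1)/2$ to $h$ on level $k$. The constraint $\Delta_1h\le0$ becomes $\Delta_1h\le r$, and the last two levels now carry a common constant $\varkappa$. The map $h(v)\mapsto h((N-1)e_1-v)-\varkappa$ shows that the volume is the same for $\varkappa$ and $-\varkappa$. By log-concavity it is at most $q_N(\ell_1,r,\ell_2)$.

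Each original value of $h$ is minus a sum of at most $N^2$ of the $t^k_i$, so $|h|\le N^4r$. Since $q_N$ increases with $r$, for every $\varepsilon>0$ we get
$$\Lambda^N\le\sum_{j\ge1}(2N^4j\varepsilon)^{2N}\,q_N(\ell_1,j\varepsilon,\ell_2)\,e^{-\lambda N^2(j-1)\varepsilon}.$$
For $r\ge1$, scaling gives $q_N(\ell_1,r,\ell_2)\le r^{N^2}q_N(\ell_1,1,\ell_2)$. So only boundedly many terms affect the exponential rate. By (3.3), $\limsup N^{-1}\log\Lambda\le F(\ell,\lambda)+\lambda\varepsilon$. ∎

## 4. The Bethe ansatz

Let $u_k=\pi(2k-N-1)/N$ for $1\le k\le N$. Brackets $\langle\cdot\rangle$ denote averages, and Log is the principal branch. For real $c_1,c_2$, the *Bethe equations* are
$$\begin{aligned}\ell_1\xi_k+\frac1N\sum_j\operatorname{Log}(\xi_k+\eta_j)&=c_1+iu_k,\\ \ell_2\eta_k+\frac1N\sum_j\operatorname{Log}(\xi_j+\eta_k)&=c_2+iu_k.\end{aligned} \tag{4.1}$$
We consider them in the convex domain $\mathcal D\subset\mathbb C^{2N}$ where $\operatorname{Re}(\xi_k+\eta_j)>0$ for all $j,k$.

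**Lemma 4.1.** Let $(\xi,\eta)\in\mathcal D$ solve (4.1), and suppose $\lambda_N=\langle\xi\rangle+\langle\eta\rangle$ is real. Put $E_N=N^{-2}\sum_{j,k}\operatorname{Log}(\xi_k+\eta_j)$. Then $e^{-NE_N}$ is an eigenvalue of $T$ with parameters $(\ell,\lambda_N)$.

*Proof.* Write $a_i=x_{i+1}-x_i$ and $b_i=y_i-y_{i+1}$, so that $x_{i+N}=x_i+N\ell_1$ and $y_{i+N}=y_i-N\ell_2$. Then (3.1) becomes
$$x_i'=x_{i+1}+t_i,\qquad y_i'=y_i+t_i.$$
Define
$$\psi(x,y)=\sum_{\rho,\rho'\in S_N}\operatorname{sgn}(\rho\rho')\ \frac{\exp\big(-\sum_i\xi_{\rho(i)}x_i-\sum_j\eta_{\rho'(j)}y_j\big)}{\prod_{1\le j<i\le N}(\xi_{\rho(i)}+\eta_{\rho'(j)})}.$$
By (4.1) the $\xi_k$ are distinct, and so are the $\eta_k$. The exponentials are therefore linearly independent, and ψ does not vanish on any open set. Exponentiating (4.1) gives
$$e^{N\ell_1\xi_k}\prod_j(\xi_k+\eta_j)=(-1)^{N-1}e^{Nc_1},\qquad e^{N\ell_2\eta_k}\prod_j(\xi_j+\eta_k)=(-1)^{N-1}e^{Nc_2}. \tag{4.2}$$

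*The unconstrained integral.* Integrate $\psi(x',y')$ over all $t\ge0$. This extends the product in the denominator to $j\le i$ and replaces $x_i$ by $x_{i+1}$. By (4.2), the factors involving $\xi_{\rho(N)}$ combine to $(-1)^{N-1}e^{-Nc_1}e^{-\xi_{\rho(N)}x_1}$. Relabelling ρ cyclically cancels the sign. So the integral equals $e^{-Nc_1}\psi(x,y)$.

*A vanishing property.* Let $\psi_i$ be obtained by replacing $(x_i,y_i)$ with $(x_i+t,y_i+t)$ in ψ and integrating over $t>0$. This inserts the factor $\xi_{\rho(i)}+\eta_{\rho'(i)}$ in each denominator. We claim that
$$\psi_i=0\quad\text{whenever }x_i=x_{i+1}\text{ or }y_i=y_{i-1}. \tag{4.3}$$
For $i<N$ the new denominator is symmetric in $\xi_{\rho(i)}$ and $\xi_{\rho(i+1)}$. So the terms cancel in pairs when $x_i=x_{i+1}$. For $i=N$ and $x_N=x_1+N\ell_1$, equation (4.2) reduces the factors involving $\xi_{\rho(N)}$ to a constant times $e^{-\xi_{\rho(N)}x_1}$. The terms then cancel on exchanging $\rho(1)$ and $\rho(N)$. The argument for $y$ is the same, using the second equation of (4.2) when $i=1$.

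*The constraints do not change the integral.* Each violation of $a',b'\ge0$ has one of two forms:
$$t_i>t_{i+1}+a_{i+1}\quad(\text{that is, }x_i'>x_{i+1}'),\qquad t_i>t_{i-1}+b_{i-1}\quad(\text{that is, }y_i'>y_{i-1}').$$
Draw these as arrows $i\to i+1$ and $i\to i-1$, and expand $\mathbf 1_\Omega$ by inclusion–exclusion over sets of arrows.

A nonempty set of arrows that can occur simultaneously has no directed cycle. So some vertex $i$ has an outgoing arrow and no incoming one. The variable $t_i$ then ranges over a half-line, at whose endpoint $x_i'=x_{i+1}'$ or $y_i'=y_{i-1}'$. By (4.3) the integral over $t_i$ is zero. Only the unconstrained term survives.

Finally, $\varphi=\psi\cdot\exp(\langle\xi\rangle\sum x_i+\langle\eta\rangle\sum y_i)$ depends only on $(a,b)$. What we have shown reads $T\varphi=e^{-N(c_1-\ell_1\langle\xi\rangle)}\varphi$. Averaging (4.1) gives $c_1-\ell_1\langle\xi\rangle=E_N$. ∎

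Now let $\theta\in\Theta$, with $\ell,\lambda,E$ as in Section 2. Define
$$\Phi_j(z)=\ell_jz+\oint_{j'}\operatorname{Log}(z+w)f_{j'}(w),\qquad c_j=\operatorname{Re}\Phi_j(p_j).$$
Then $\Phi_j'=f_j$, and $n_j=1$ gives $\Phi_j(p_j)=c_j+i\pi$.

**Lemma 4.2.** Let $\delta>0$. There are curves $\xi,\eta:[-\pi,\pi]\to\{\operatorname{Re}z\ge\delta\}$, depending analytically on θ, with
$$\xi(\pi)=p_1,\quad \eta(\pi)=p_2,\quad |\xi'|\le1/\ell_1,\quad |\eta'|\le1/\ell_2,$$
and
$$\ell_1\xi(u)+\langle\operatorname{Log}(\xi(u)+\eta)\rangle=c_1+iu,\qquad \ell_2\eta(u)+\langle\operatorname{Log}(\xi+\eta(u))\rangle=c_2+iu. \tag{4.4}$$
For φ analytic on the right half-plane, $\langle\phi(\xi)\rangle=\oint_1\phi f_1$ and $\langle\phi(\eta)\rangle=\oint_2\phi f_2$.

*Proof.* By (2.3), $\operatorname{Re}f_1\ge\ell_1$. So $\operatorname{Im}\Phi_1(z)$ has the sign of $\operatorname{Im}z$.

Solve $\xi'=i/f_1(\xi)$ backwards from $\xi(\pi)=p_1$. Then $\Phi_1(\xi(u))=c_1+iu$, so $\xi(u)$ lies in the upper half-plane while $u>0$. There $\operatorname{Re}\xi'=\operatorname{Im}f_1/|f_1|^2\le0$, again by (2.3). Hence, as $u$ decreases, ξ stays in $\operatorname{Re}z\ge\delta$, and it reaches the real axis at $u=0$.

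Extend ξ by conjugation, and construct η in the same way. Deforming the segments onto these curves gives the formulas for the averages. Then (4.4) follows. ∎

In particular $\lambda=\langle\xi\rangle+\langle\eta\rangle$. By Frullani's integral, $E$ is the average of $\operatorname{Log}(\xi(u)+\eta(v))$ over $u$ and $v$. Also
$$2\delta\le\lambda\le2\delta+\pi/\ell_1+\pi/\ell_2,\qquad c_1=E+\ell_1\langle\xi\rangle. \tag{4.5}$$

**Proposition 4.3.** If $\delta>0$, then $F(\ell,\lambda)=-E$.

*Proof.* Fix $\alpha_1,\alpha_2$ and $\delta_0>0$, and let δ range over $[\delta_0,\infty)$. By Lemma 2.2(b), ℓ stays in a compact subset of $(0,\infty)^2$.

*Step 1: exact solutions of (4.1).* Let $\mathcal B:\mathcal D\to\mathbb C^{2N}$ be the left side of (4.1). For $z\ne z'$ in the right half-plane, $(\operatorname{Log}z-\operatorname{Log}z')/(z-z')$ is an average of values $1/w$, so it has positive real part. Apply this to each sum $\xi_k+\eta_j$. We obtain, for the Hermitian inner product,
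$$\operatorname{Re}\big(\mathcal B(Z)-\mathcal B(Z'),\,Z-Z'\big)\ge\min(\ell_1,\ell_2)\,\|Z-Z'\|^2. \tag{4.6}$$

Let $Z^\circ=(\xi(u_k),\eta(u_k))_k$. Comparing the integrals in (4.4) with Riemann sums, $Z^\circ$ satisfies each equation of (4.1) up to $O(1/N)$, uniformly in δ. The Euclidean norm of the residual is thus $O(N^{-1/2})$.

The ball of radius $\delta_0/2$ about $Z^\circ$ lies in $\mathcal D$. For large $N$, (4.6) shows that the difference of the two sides of (4.1) points outward on its boundary. By Brouwer's theorem, (4.1) has a solution in the ball.

By (4.6) this solution is within $O(N^{-1/2})$ of $Z^\circ$ and is unique in $\mathcal D$. Uniqueness makes it continuous in δ and invariant under conjugation combined with $k\mapsto N+1-k$. So $\lambda_N$ and $E_N$ are real, and $\lambda_N\to\lambda$, $E_N\to E$.

*Step 2: the eigenvalue is the top one for large δ.* Fix a large $N$ and let $\delta\to\infty$. The differences $\xi_k-\xi_j$ and $\eta_k-\eta_j$ stay bounded. So $(\xi_k+\eta_j)/\lambda_N\to1$. Then (4.1) gives $\ell_1(\xi_k-\langle\xi\rangle)\to iu_k$, and likewise for η.

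Evaluating two Vandermonde determinants, a suitable multiple of φ converges uniformly on the rescaled Ω to
$$\varphi_0=\prod_{j<k}\sin\frac{\pi(x_k-x_j)}{N\ell_1}\,\sin\frac{\pi(y_j-y_k)}{N\ell_2}.$$
This function is nonnegative, and positive at $o$. Replace φ by the real part of that multiple.

The log-concave probability measures on Ω with barycentre $o$ form a weakly compact set. Each has convex support, which must contain $o$. So $\int\varphi_0\,d\nu\ge2\varepsilon_N>0$ for all such ν. For large δ it follows that $\int\varphi\,d\nu\ge\varepsilon_N$ for all such ν.

The measure $\phi\mapsto\int T^m\phi\,/\int T^m1$ is of this kind, by Prékopa's theorem and cyclic symmetry. Hence
$$e^{-mNE_N}\int\varphi=\int T^m\varphi\ge\varepsilon_N\int T^m1\qquad\text{for all }m.$$
By Lemma 3.1, $e^{-NE_N}\ge\Lambda$. Since $e^{-NE_N}$ is an eigenvalue, equality holds.

*Step 3: continuation.* Consider the set of $\delta\ge\delta_0$ where $e^{-NE_N}=\Lambda$. It is nonempty by Step 2. It is closed, because the spectral radius of a compact operator is norm-continuous. It is also open. Indeed $\Lambda^2$ is a simple isolated eigenvalue of $T^2$, so for nearby δ there is exactly one eigenvalue near it, and this must equal both $\Lambda^2$ and $e^{-2NE_N}$.

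So equality holds at $\delta_0$. Let $N\to\infty$ and apply Proposition 3.2. ∎

## 5. Proof of Theorem 1

**Variation of $E$.** Let $\delta>0$, and let a dot denote a directional derivative in θ. Define
$$\chi_1(z)=\dot c_1-\dot\ell_1z-\Big\langle\frac{\dot\eta}{z+\eta}\Big\rangle,\qquad \chi_2(z)=-\dot c_2+\dot\ell_2z+\Big\langle\frac{\dot\xi}{z+\xi}\Big\rangle .$$
Differentiating (4.4) gives $\chi_1(\xi)=f_1(\xi)\dot\xi$ and $\chi_2(\eta)=-f_2(\eta)\dot\eta$. By Lemma 4.2,
$$\chi_1=\dot c_1-\dot\ell_1z+\mathsf C_2\chi_2,\qquad \chi_2=-\dot c_2+\dot\ell_2z+\mathsf C_1\chi_1,$$
$$\oint_1\chi_1=\langle\dot\xi\rangle,\qquad \oint_2\chi_2=-\langle\dot\eta\rangle .$$
Apply (2.4) with $f^{(1)}$, for which $L=(\ell_1+s_1,-s_1)$:
$$\ell_1\langle\dot\xi\rangle+s_1\dot\lambda=\dot c_1-m_{11}\dot\ell_1+m_{21}\dot\ell_2 .$$
Since $E=c_1-\ell_1\langle\xi\rangle$ and $\langle\xi\rangle=m_{11}+m_{12}$, this says
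$$\dot E=s_1\dot\lambda-\gamma_0\dot\ell_1-\gamma_2\dot\ell_2. \tag{5.1}$$

Suppose $\dot\ell=0$ and $\dot\lambda=0$. Then χ solves (2.1) with $n=\langle\dot\xi\rangle(1,1)$, so $\chi=\langle\dot\xi\rangle f$. Thus $\dot\xi=-\dot\eta$ is a real constant. At $u=\pi$ this forces $\dot\theta=0$.

Hence $\theta\mapsto(\ell,\lambda)$ is a local analytic diffeomorphism on $\{\delta>0\}$. Let $\mathcal U$ be its image, an open set. By Proposition 4.3 and (5.1), $F$ is real analytic on $\mathcal U$, with
$$(\partial_{\ell_1}F,\ \partial_{\ell_2}F,\ \partial_\lambda F)=(\gamma_0,\ \gamma_2,\ -s_1). \tag{5.2}$$

**The formula.** Where $F$ is differentiable in λ, every maximiser $r$ in its definition equals $-\partial_\lambda F$. So $-\sigma(s(\theta))-\lambda s_1=-E$ when $\delta>0$. By continuity this holds on all of Θ.

**Surjectivity.** Fix ℓ. By Lemma 2.2(b), the Poincaré–Miranda theorem applies on the box $\alpha_j\in[\pi/(2\ell_j),\pi/\ell_j]$. For every $\delta\ge0$ it gives a point θ with $(s_0,s_2)=\ell$. For $\delta=0$ this point has $s_1=\min(\ell_1,\ell_2)$, by Lemma 2.2(c). Taking $\delta>0$ shows that $\{\lambda:(\ell,\lambda)\in\mathcal U\}$ is nonempty. Let $I$ be a component of this set.

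On $I$ the function $s_1=-\partial_\lambda F$ is analytic, nonincreasing and smaller than $\min(\ell_1,\ell_2)$. Let λ tend to a finite endpoint of $I$. By Lemma 2.2(b) and (4.5), the corresponding points θ have a limit point in Θ. It must have $\delta=0$, because the endpoint is not in $\mathcal U$. So $s_1\to\min(\ell_1,\ell_2)$.

By monotonicity this cannot happen at the right endpoint. Hence $I=(\lambda_*,\infty)$ for some $\lambda_*\ge0$. As $\lambda\to\infty$, (4.5) gives $\delta\to\infty$, and so $s_1\to0$ by Lemma 2.2(d). Thus $s_1$ takes every value in $(0,\min(\ell_1,\ell_2))$.

**The symmetric point.** Take $\theta=(1,1,0)$. Let $\vartheta=\operatorname{arccot}z$, analytic off $[-i,i]$ and zero at infinity. Put
$$f(z)=2\sqrt3\,\sin\Big(\frac\vartheta3+\frac\pi6\Big)=\sqrt3+\frac1z-\frac{\sqrt3}{18z^2}+\cdots .$$
Near $\pm i$ it is $O(|z\mp i|^{-1/6})$, so $f-\sqrt3\in\mathcal H$.

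At $z=i\tanh y$, the right and left boundary values of ϑ are $\pm\pi/2-iy$. The identity $\sin(\frac\pi3-x)+\sin x=\sin(\frac\pi3+x)$ shows that the jump of $f$ at $z$ equals the right boundary value of $f$ at $-z$. This is also the jump of $\mathsf C_jf$. By Liouville's theorem, $f=\sqrt3+\mathsf C_jf$.

So $f_1=f_2=f$ solves (2.1) with $n=(1,1)$. With Lemma 2.2(c), this gives $s=(\sqrt3,\sqrt3,\sqrt3)$ and $-g_j'(0)=\sqrt3/18$.

The identity $c_1=E-\ell_1g_1'(0)$ from (4.5) extends to $\delta=0$ by continuity. Hence $\sigma(s)=E-\lambda s_1=c_1-\frac16-\frac13$.

To find $c_1=\operatorname{Re}\Phi_1(i)$, integrate $f$ along $z=i\coth y$. There $\operatorname{Im}f=-3\sinh(y/3)$, and $\operatorname{Re}\Phi_1(iv)=\log v+o(1)$ as $v\to\infty$. Therefore
$$c_1=\lim_{\varepsilon\to0}\Big(-\log\varepsilon-3\int_\varepsilon^\infty\frac{\sinh(y/3)}{\sinh^2y}\,dy\Big).$$
Integrate by parts and substitute $x=e^{-y/3}$. Up to $o(1)$,
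$$3\int_\varepsilon^\infty\frac{\sinh(y/3)}{\sinh^2y}\,dy=1+3\int_0^{e^{-\varepsilon/3}}\Big(-1+\frac1{1-x^2}-\frac{x^2}{1-x^6}\Big)dx=-2+\log\frac{6\sqrt3}\varepsilon .$$
So $\sigma(\sqrt3,\sqrt3,\sqrt3)=\frac32-\log(6\sqrt3)$. By (1.1), $e^{-\sigma(1,1,1)}=6e^{-3/2}$. ∎

We record the gradient. Let $\mathcal O=\{0<s_1<\min(s_0,s_2)\}$, which is the image of $\{\delta>0\}$.

**Lemma 5.1.** For every $\theta\in\Theta$, the vector $\gamma(\theta)$ is a supergradient of $-\sigma$ at $s(\theta)$. On $\mathcal O$, σ is differentiable and $\nabla\sigma=-\gamma$.

*Proof.* Let $\delta>0$, and let $\tilde\gamma$ be any supergradient of $-\sigma$ at $s(\theta)$. Then $s_1$ is a maximiser in the definition of $F(\ell,\lambda')$ for all $\lambda'>0$ between λ and $\tilde\gamma_1$. On $I$, the function $\partial_\lambda F$ is analytic and nonconstant. Hence $\tilde\gamma_1=\lambda$.

It follows that $(\tilde\gamma_0,\tilde\gamma_2)$ is a supergradient of $F(\cdot,\lambda)$ at ℓ. By (5.2), $\tilde\gamma=\gamma$. So the supergradient is unique. The case $\delta=0$ of the first claim follows by continuity. ∎

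## 6. Isomonodromy: Theorems 2 and 4

Let $\delta>0$ and $c\in\mathbb R$. Put
$$z_1=c+\delta+i\alpha_1,\quad z_2=\bar z_1,\quad z_3=c-\delta+i\alpha_2,\quad z_4=\bar z_3,\qquad z_{jk}=z_j-z_k .$$
Let $Y(z)$ be the matrix whose columns are $(f_1(z-c),f_2(c-z))^T$ for the solutions with $L=e_1$ and $L=e_2$.

By (2.1), the first row of $Y$ is analytic off $[z_4,z_3]$, where it jumps by $\pm$ the second row. The second row is analytic off $[z_2,z_1]$, where it jumps by $\pm$ the first row. Near $z_j$,
$$Y=(I+N_j\log(z-z_j))\,\hat Y_j,$$
where $\hat Y_j$ is holomorphic and $N_j$ is constant with a single nonzero, off-diagonal entry.

Thus $\det Y$ is entire, and $Y(\infty)=I$ gives $\det Y=1$. The jump matrices are constant. So, with $d$ the differential in $z$ and in the parameters, Liouville's theorem gives
$$Y^{-1}dY=\sum_jR_j\,d\log(z-z_j),\qquad R_j=(\hat Y_j^{-1}N_j\hat Y_j)(z_j). \tag{6.1}$$
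Here $R_j^2=0$ and $\sum_jR_j=0$. The compatibility condition of (6.1) is the Schlesinger system
$$dR_j=\sum_{k\ne j}[R_j,R_k]\,d\log z_{jk}. \tag{6.2}$$

Expand $Y=I+Y_1/z+Y_2/z^2+\cdots$, and let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. From (2.1),
$$Y_1=JK,\qquad S:=Y_1^{-1}=HJ^{-1},\qquad W:=Y_2S=\begin{pmatrix}c-m_{22}&m_{21}\\-m_{12}&c+m_{11}\end{pmatrix}. \tag{6.3}$$
The matrix $Y_1$ is traceless, so $Y_1^2=\kappa I$ with $\kappa=-\det K\neq0$. Put $B_n=\sum_jz_j^nR_j$. Expanding (6.1) at infinity gives
$$Y_1=-B_1,\quad 2Y_2=\kappa I-B_2,\quad dY_1=-\sum_jR_j\,dz_j,\quad dY_2=-\sum_j(Y_1+z_j)R_j\,dz_j. \tag{6.4}$$

Let $R(z)=\sum_jR_j/(z-z_j)$. Its square is scalar, has only simple poles, and is asymptotic to $\kappa z^{-4}I$. Hence
$$R(z)^2=\frac{\kappa}{\prod_j(z-z_j)}\,I. \tag{6.5}$$
The coefficient of $z^{-5}$ gives $\operatorname{tr}B_1B_2=4c\kappa$. So $\operatorname{tr}W=2c$, that is, $m_{11}=m_{22}$. By continuity and Lemma 2.2(c),
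$$\text{at }\delta=0:\qquad \gamma_1=\gamma_0\ \text{ if }\alpha_1\ge\alpha_2,\qquad \gamma_1=\gamma_2\ \text{ if }\alpha_1\le\alpha_2. \tag{6.6}$$

We will also use that
$$\beta\mapsto\gamma(1,\beta,0)\text{ is real analytic on }(0,1). \tag{6.7}$$
To see this, note that the $z_j$ remain distinct at $\theta=(1,\beta,0)$. The $R_j$ are determined linearly by $B_0,\dots,B_3$, which are polynomials in the coefficients of $Y$ at infinity. So the $R_j$ extend continuously to $\delta=0$. In the limit they still solve (6.2) as an ordinary differential equation in β with analytic coefficients. They are therefore analytic in β, and so is γ.

**Proof of Theorem 2.** Put $t_{jk}=\operatorname{tr}R_jR_k$ and $\tau=\operatorname{tr}R_1R_2R_3$. From $R_j^2=0$ and $\sum R_j=0$ we get
$$t_{12}=t_{34},\qquad t_{13}=t_{24},\qquad t_{14}=t_{23}=-t_{12}-t_{13}.$$
Writing $R_j=v_jv_j^TJ$ with $v_j\in\mathbb C^2$ gives $\tau^2=-t_{12}t_{13}t_{23}$. Also
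$$z_{12}z_{34}=-4\alpha_1\alpha_2,\qquad z_{13}z_{24}=4\alpha_1\alpha_2X,\qquad z_{14}z_{23}=4\alpha_1\alpha_2(1+X).$$
The trace of a triple product is alternating on traceless $2\times2$ matrices. So (6.2) yields
$$dt_{12}=-\frac{2\tau\,dX}{X(1+X)},\qquad dt_{13}=-\frac{2\tau\,dX}{1+X}.$$
The level sets of $X$ are connected, so $t_{12}$ and $t_{13}$ are functions of $X$.

Next, $\kappa=\sum_{j<k}t_{jk}z_jz_k=t_{12}z_{13}z_{24}+t_{13}z_{12}z_{34}$. Since $\kappa=-4\alpha_1\alpha_2\zeta$, we obtain
$$\zeta=t_{13}-Xt_{12},\qquad \zeta'=-t_{12},\qquad X(1+X)\zeta''=2\tau .$$
The relation $\tau^2=-t_{12}t_{13}t_{23}$ is now the stated differential equation.

By Lemma 5.1 and (6.3), $-d\sigma=\gamma\cdot ds=\operatorname{tr}(W\,dS)$. Substitute $S=-B_1/\kappa$ and (6.4), using $\operatorname{tr}(B_1\,dB_1)=d\kappa$:
$$-d\sigma=-\frac{d\kappa}{2\kappa}-\frac{\operatorname{tr}(B_2B_1\,dB_1)}{2\kappa^2}.$$
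By the alternating property and $\sum R_j=0$, the last trace is τ times the determinant with rows $(z_j^2),(z_j),(dz_j),(1)$. That determinant equals $z_{12}^2z_{34}^2\,dX$. Indeed, both forms vanish on infinitesimal Möbius maps, and both have $dz_1$-coefficient $z_{23}z_{24}z_{34}$. Since $-1/\kappa=\det H=s_0s_1+s_1s_2+s_2s_0$, we conclude that
$$d\Big(-\sigma-\tfrac12\log\det H\Big)=-\frac{\tau\,dX}{2\zeta^2}=-\frac{X(1+X)\zeta''}{4\zeta^2}\,dX .$$
Let $\theta\to(1,1,0)$, where $X=0$, $\det H=9$ and $e^{-\sigma}=6\sqrt3e^{-3/2}$. This fixes the constant of integration and gives $\zeta(0)=1/36$. The formula extends to $\delta=0$ by continuity. ∎

**Proof of Theorem 4.** Write $d\mathbf x=(dx,dy)^T$. The symmetric matrix field $H$ is minus a Hessian exactly when $H\,d\mathbf x$ is closed. By Lemma 5.1, the Euler–Lagrange equation is
$$\partial_x^2m_{12}+\partial_y^2m_{21}=\partial_x\partial_y(m_{11}+m_{22}).$$
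This is the condition for the existence of $c$ with
$$\partial_xc=\partial_xm_{22}-\partial_ym_{21},\qquad \partial_yc=\partial_xm_{12}-\partial_ym_{11}.$$
By (6.3), these two equations say that $WJ\,d\mathbf x=Y_2H\,d\mathbf x$ is closed.

Put $\omega_j=R_jH\,dz_j\wedge d\mathbf x$. By (6.4),
$$d(H\,d\mathbf x)=S\sum_j\omega_j,\qquad d(Y_2H\,d\mathbf x)=(W-Y_1)\sum_j\omega_j-\sum_jz_j\omega_j .$$
So statement 1 holds exactly when $\sum\omega_j=\sum z_j\omega_j=0$ for some $c$.

These two conditions force every $\omega_j$ to vanish. Indeed, $V(z)=\sum_j\omega_j/(z-z_j)$ is then $O(z^{-3})$. Since $R_j\omega_j=0$, the rational function $R(z)V(z)$ has at most four simple poles. It is $O(z^{-5})$, so it is zero. By (6.5), $V=0$.

Finally, $R_j$ has rank one, and its row space is spanned by the row of $Y$ that is regular at $z_j$. The columns of $YH$ come from $f^{(1)}$ and $f^{(2)}$. Since $z_1=w_1$ and $z_4=-w_2$, the equations $\omega_1=\omega_4=0$ read
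$$dw_j\wedge\big(f_j^{(1)}(p_j)\,dx+f_j^{(2)}(p_j)\,dy\big)=0,\qquad j=1,2.$$
The equations $\omega_2=\omega_3=0$ are their conjugates. This is statement 2. ∎

## 7. Proof of Theorem 3

Throughout, "supergradient" refers to $-\sigma$. By (1.1), every supergradient γ at $s$ satisfies $\gamma\cdot s=1$.

**Step 1. If $s\in\mathcal O$, then $\gamma=-\nabla\sigma(s)$ is a supergradient at no other point.**

Suppose γ is also a supergradient at $s+v$, with $v\ne0$. Then it is one along the whole segment, $\gamma\cdot v=0$, and σ is constant on the segment. Put $\ell(r)=(s_0+rv_0,\,s_2+rv_2)$. For small $r\ge0$ the point $(\ell(r),\gamma_1)$ lies in $\mathcal U$, and there
$$F=-\sigma(s)-\gamma_1(s_1+rv_1),\qquad \nabla F=(\gamma_0,\ \gamma_2,\ -s_1-rv_1).$$
By analyticity, these identities hold on the maximal open interval $I\ni0$ on which $(\ell(r),\gamma_1)\in\mathcal U$. By (5.2), for each $r\in I$ there is $\theta_r$ with
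$$s(\theta_r)=s+rv\in\mathcal O,\qquad \gamma(\theta_r)=\gamma,\qquad \sigma(s+rv)=\sigma(s).$$

Since $\mathcal O$ contains no line, $I$ has a finite endpoint. Let $r_*$ be any finite endpoint. By (1.1), $s+r_*v$ has positive coordinates. By Lemma 2.2(b) and (4.5), the $\theta_r$ have a limit point in Θ as $r\to r_*$. By maximality of $I$ it has $\delta=0$. Hence $s+r_*v\notin\mathcal O$, and (6.6) gives $\gamma_1\in\{\gamma_0,\gamma_2\}$.

Suppose $\gamma_1=\gamma_0$; the other case is symmetric. Then γ is also a supergradient at $(s_1,s_0,s_2)$. So we may repeat the argument with $v=(s_0-s_1)(-1,1,0)$. For this $v$ the left endpoint $r_*<0$ is finite, because $s_1+rv_1$ must stay positive. But for $r<0$, a point $s+rv$ with positive coordinates lies in $\mathcal O$. This is a contradiction.

**Step 2. σ is affine on no segment.**

Suppose σ is affine on a segment with direction $v$. A supergradient at an interior point of the segment is a supergradient along all of it, and is therefore orthogonal to $v$. In particular the segment does not lie on a ray from the origin.

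By Step 1 and symmetry, we may shrink the segment and assume that it lies in $\{s_0=s_1<s_2\}$. Scaling θ by a positive factor divides $s$ and multiplies γ by that factor. So, by Theorem 1 and Lemma 2.2, each point of the segment is proportional to $s(1,\beta,0)$ for some $\beta\in(0,1)$.

Hence $\gamma(1,\beta,0)\cdot v=0$ for uncountably many β. By (6.7) and continuity, this holds for all $\beta\in(0,1]$. At $\beta=1$, (6.6) makes γ proportional to $(1,1,1)$. Since $v_0=v_1$, it follows that $v$ is proportional to $(1,1,-2)$. Using (6.6) again, $\gamma(1,\beta,0)$ has three equal entries for every β.

By symmetry, a point $s$ of the segment therefore shares a supergradient with all permutations of $s$. It then shares that supergradient with every point of the triangle they span. This triangle meets $\mathcal O$, which contradicts Step 1. ∎
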